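\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}[1]{\mathbb{E}\left\{#1\right\}}
\newcommand{\pk}[1]{\mathbb{P}\left\{#1\right\}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\td}{\,\mathrm{d}}
\newcommand{\prooftheo}[1]{\medskip\noindent\textsc{Proof of Theorem} \ref{#1}.}
\newcommand{\prooflem}[1]{\smallskip\noindent\textsc{Proof of Lemma} \ref{#1}.}
\newcommand{\QED}{\hfill$\Box$\medskip}

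\begin{document}

\title{Approximation of the Minimax Regret of Product Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}: We determine the minimax regret under logarithmic loss of an
arbitrary family of product distributions within a factor $12$. The sample spaces are
arbitrary and the likelihood ratios may be unbounded. The answer is the sum of a metric
entropy and a local width, which is the expected supremum of a sum of independent
max-stable processes with Gumbel margins. The same width decides when the regret has the
order of the average-case redundancy. For Bernoulli models bounded away from $0$ and $1$
we also obtain a purely geometric formula.

\section{Introduction}

Let $(\cX_i,\mu_i)$, $1\le i\le n$, be $\sigma$-finite measure spaces and let $T$ be a
non-empty family of probability densities of the form $p(x)=\prod_{i=1}^n p_i(x_i)$ with
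respect to $\mu=\mu_1\otimes\cdots\otimes\mu_n$. We call $T$ a \emph{product model}.
Examples are all i.i.d.\ models, all fixed design regression models with independent
responses, and all classes of static experts. The \emph{minimax regret} of $T$ is
\begin{equation}\label{regret}
\cR(T):=\inf_Q\,\sup_{p\in T}\,\operatorname*{ess\,sup}_{x}\,\log\frac{p(x)}{Q(x)}
=\log\int\sup_{p\in T}p(x)\,\mu(\mathrm{d}x),
\end{equation}
where $Q$ runs over all probability densities on the product space. The second equality is
due to Shtarkov \cite{Sht}. Suprema of uncountable families of functions are taken in the
essential sense, so their integrals and expectations are suprema over finite subfamilies.

The number $\cR(T)$ is the price, on the worst sequence, of coding or predicting as well as
the best member of $T$ in hindsight; see \cite{MF,CL06}. Its average-case counterpart is the
\emph{redundancy}
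\[
\cC(T):=\inf_Q\,\sup_{p\in T}\KL(p\,\|\,Q)\le\cR(T),
\]
with $\KL$ the Kullback--Leibler divergence. For regular i.i.d.\ models with $d$ parameters
both quantities grow like $\frac d2\log n$, see \cite{Ris}. For large models the redundancy
is governed, under suitable conditions, by metric entropy \cite{HO,YB}, but the regret can be
of a much larger order. The problem is then to find a measure of complexity that gives the
order of $\cR(T)$ for every model.

Upper bounds by chaining in the uniform norm of the log-likelihood go back to Opper and
Haussler \cite{OH} and to Cesa-Bianchi and Lugosi \cite{CL01}. Gr\"unwald and Mehta \cite{GM}
used localized empirical processes. These bounds need bounded log-likelihood ratios. For
binary outcomes, probabilities close to $0$ or $1$ are treated in \cite{RS,BFR,WHGS,JPR}.
Those bounds are sharp for particular classes or in particular entropy regimes, often up to
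logarithmic factors, and \cite{BFR} shows that entropy in the uniform norm does not determine
the regret.

To our knowledge, a characterization up to universal constants for \emph{all} parameter sets
has so far been available only in the Gaussian location model. For the model
$\{N(a,I_n):a\in A\}$, $A\subset\R^n$, Mourtada \cite{Mou} proved that the regret is
comparable to
\begin{equation}\label{mourtada}
\inf_{r>0}\Big\{\log N_2(A,r)+\sup_{a\in A}w\big(A\cap B_2(a,r)\big)\Big\}.
\end{equation}
Here $B_2(a,r)$ is the Euclidean ball, $N_2$ is the corresponding covering number, and
$w(S)=\E{\sup_{t\in S}\langle t,g\rangle}$, $g\sim N(0,I_n)$, is the Gaussian width.

To go beyond this case one needs a substitute for $w$. Neither the Hellinger geometry of the
model nor the likelihood process under one of its members can serve, see
Remark \ref{rem1} iv). We use instead a max-stable process. Let $\Pi_1,\dots,\Pi_n$ be
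independent Poisson point processes, $\Pi_i$ having intensity
$\mu_i(\mathrm{d}x)\,\mathrm{d}t$ on $\cX_i\times(0,\infty)$. For integrable $f\ge0$ on
$\cX_i$ put
\begin{equation}\label{eta}
\eta_i(f):=\sup_{(x,t)\in\Pi_i}\frac{f(x)}{t}.
\end{equation}
This is de Haan's spectral construction \cite{dH}. With $\gamma$ the Euler constant, define
\begin{equation}\label{width}
G(p):=\sum_{i=1}^n\big(\log\eta_i(p_i)-\gamma\big),\qquad
\cW(T):=\E{\sup_{p\in T}G(p)}.
\end{equation}
Each $G(p)$ is a sum of $n$ independent centered Gumbel variables. We call $\cW(T)$ the
\emph{Gumbel width} of $T$. Distances are measured by the R\'enyi divergence of order $1/2$,
\[
D(p,q):=-2\log\rho(p,q)\in[0,\infty],\qquad \rho(p,q):=\int\sqrt{pq}\td\mu .
\]

Our first result compares the regret with the Gumbel width in both directions.

\begin{theo}\label{T1}
For every product model $T$ and every product density $q$
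\begin{equation}\label{exp}
\E{\sup_{p\in T}\exp\Big(\tfrac12\big[G(p)-G(q)-D(p,q)\big]\Big)}\le e^{\cR(T)},
\end{equation}
and
\begin{equation}\label{sandwich}
\cR(T)\ \le\ \cW(T)\ \le\ 2\cR(T)+\sup_{p\in T}D(p,q).
\end{equation}
\end{theo}

The left inequality in \eqref{sandwich} is the Gumbel perturbation bound for partition
functions of Hazan and Jaakkola \cite{HJ}, applied to \eqref{regret}. See \cite{BS} for an
earlier version for counting problems and \cite{MTM} for Gumbel perturbations on continuous
spaces. The new part is \eqref{exp}, which yields the converse. It rests on a
one-coordinate inequality that holds with arbitrary weights and therefore tensorizes
without loss.

From Theorem \ref{T1} we derive a formula of the type \eqref{mourtada} for every product
model, with explicit constants. The passage from a local two-sided comparison to a global
formula follows the scheme of \cite{Mou}. Independence is essential in our argument:
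experts that depend on past outcomes, and side information chosen adaptively as in
\cite{RS,BFR,JPR}, are not covered.

The paper is arranged as follows. Section 2 contains the result for general product models
and Section 3 deals with Bernoulli models. The theorems are proved in Section 4. Three
lemmas and the results quoted from the literature are collected in Section 5.

\section{Regret of General Product Models}

For $q\in T$ and $s\ge0$ let $B(q,s):=\{p\in T:D(p,q)\le s\}$. Denote by $N(T,s)$ the
smallest number, possibly infinite, of such sets that cover $T$, and define the local
Gumbel width by
\[
\cW(T,s):=\sup_{q\in T}\cW\big(B(q,s)\big).
\]
The following theorem is the main result of the paper.

\begin{theo}\label{T2}
Let $T$ be any product model.

i) We have
\begin{equation}\label{main}
\cR(T)\ \le\ \inf_{s\ge0}\Big\{\log N(T,s)+\cW(T,s)\Big\}\ \le\ 12\,\cR(T).
\end{equation}

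ii) If $\cC=\cC(T)$ is finite, then
\begin{equation}\label{main2}
\tfrac12\,\cW(T,8\cC)-4\cC\ \le\ \cR(T)\ \le\ \cW(T,8\cC)+2\cC .
\end{equation}
In particular, $\cW(T,8\cC)+2\cC$ lies between $\cR(T)$ and $12\cR(T)$.
\end{theo}

\begin{remark}\label{rem1}
i) Along any sequence of product models with finite redundancy, the regret is of the order
of the redundancy if and only if $\cW(T,8\cC)=O(\cC)$. If instead $\cC=o(\cR)$, then
\eqref{main2} gives the regret within a factor $2+o(1)$.

ii) For an i.i.d.\ model, $G$ is an ordinary centered empirical process. Its observations
are $\Pi_1,\dots,\Pi_n$ and its index class consists of the functions $\log\eta_1(p_1)$.
Lemma \ref{L1}, used in both directions, gives for probability densities $f,h$
\[
\E{\cosh\Big(\tfrac12\log\frac{\eta_1(f)}{\eta_1(h)}\Big)}
\le 1+\frac12\int(\sqrt f-\sqrt h)^2\td\mu_1 .
\]
So the increments satisfy Bernstein's moment condition with respect to the Hellinger
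distance, however large the likelihood ratios are.

iii) In the Gaussian location model $D(a,a')=|a-a'|^2/4$. If $S\subset B_2(a,r)$, then
\eqref{sandwich} and \eqref{gauss} below give
\[
w(S)-r^2/2\le\cW(S)\le2w(S)+r^2/4 .
\]
Thus the local Gumbel width reduces to the local Gaussian width in \eqref{mourtada}, up to
a constant factor and a multiple of the squared radius.

iv) No formula involving only the distances $D$ can hold for all product models. Let
$\varepsilon=n^{-1/2}$, $n\ge2$, and let $T$ consist of the $n$ Bernoulli product laws with
mean vectors $\varepsilon e_1,\dots,\varepsilon e_n$, where $(e_j)$ is the standard basis.
Any two of them are at distance $D=-2\log(1-\varepsilon)$, and
\[
\cR(T)=\log(1-\varepsilon+n\varepsilon)\to\infty,\qquad n\to\infty .
\]
The Gaussian model with means $\alpha e_1,\dots,\alpha e_n$, where
$\alpha^2=-4\log(1-\varepsilon)$, has the same distances. Its regret is at most
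$\alpha\sqrt{2\log n}\to0$.

The same $T$ shows that $\cW$ cannot be replaced in \eqref{main2} by the expected maximal
log-likelihood ratio under a member of the model. Indeed,
$\cC(T)\le\varepsilon\log n\to0$, and for every $q\in T$ we have
$\sup_{p\in T}\log(p(X)/q(X))=0$ almost surely when $X\sim q$.

v) The exponent $1/2$ in \eqref{exp} cannot be increased. Take $n=1$, densities
$q,h^1,\dots,h^M$ with disjoint supports, and
$T=\{(1-\lambda/M)q+(\lambda/M)h^j:j\le M\}$. As $M\to\infty$, the distances to $q$ tend to
$0$ and $e^{\cR(T)}\to1+\lambda$. With an exponent $\beta\in(0,1)$ in place of $1/2$, the
left side of \eqref{exp} tends to
\[
\E{\max(1,\lambda\cE/\cE')^\beta}=1+\frac{\beta}{1-\beta}\,\lambda+o(\lambda),
\qquad\lambda\downarrow0,
\]
where $\cE,\cE'$ are independent unit exponential variables. This forces $\beta\le1/2$. We
do not claim that the constant $12$ is optimal.
\end{remark}

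\section{Regret of Bernoulli Models}

We now consider the prediction of a binary sequence with static experts. A point
$a\in[0,1]^n$ is identified with the law of independent Bernoulli variables with means
$a_1,\dots,a_n$. Every non-empty $A\subset[0,1]^n$ is then a product model, with
\[
D(a,a')=-2\sum_{i=1}^n\log\Big(\sqrt{a_ia_i'}+\sqrt{(1-a_i)(1-a_i')}\Big).
\]
Put
\[
\zeta(t,u):=\log\max\Big(\frac tu,\frac{1-t}{1-u}\Big)-1,\qquad t\in[0,1],\ u\in(0,1).
\]
The regret of the Gaussian location model with mean set $S\subset\R^n$ is the logarithm of
the Wills functional (see \cite{Vit,Mou}), which we write as
\[
\cG(S):=\log\E{\sup_{t\in S}e^{\langle t,g\rangle-|t|^2/2}}.
\]
With $B_1^n$ the unit ball of $\ell_1^n$, define
\[
\cK(A):=\inf\big\{\cG(S)+\tau:\ S\subset\R^n,\ \tau\ge0,\ A\subset S+\tau B_1^n\big\}.
\]

\begin{theo}\label{T3}
Let $A\subset[0,1]^n$ be non-empty.

i) With $U_1,\dots,U_n$ independent and uniform on $(0,1)$, the quantity
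\[
\inf_{s\ge0}\bigg\{\log N(A,s)
+\sup_{a'\in A}\E{\sup_{a\in B(a',s)}\ \sum_{i=1}^n\zeta(a_i,U_i)}\bigg\}
\]
lies between $\cR(A)$ and $12\cR(A)$.

ii) There is a universal constant $c>0$ such that, if $A\subset[\delta,1-\delta]^n$ for
some $\delta\in(0,1/2]$, then
\begin{equation}\label{Kfun}
c\,\delta^2\,\cK(A)\ \le\ \cR(A)\ \le\ \frac{44}{\delta}\,\cK(A).
\end{equation}
\end{theo}

\begin{remark}
i) The Gaussian width in \eqref{mourtada} is a metric quantity by the majorizing measure
theorem \cite{Tal}. Hence \eqref{Kfun} expresses the regret through the $\ell_1$ and
$\ell_2$ geometry of $A$ alone. It is the counterpart, for the regret, of the theorem of
Bednorz and Lata\l a \cite{BL} on Bernoulli processes, which enters its proof.

ii) The $\ell_1$ term is needed. For $A=\{\frac12(1,\dots,1)+\frac14e_j:j\le n\}$ we have
$\cR(A)\le\log\frac32$, whereas $\cG(A)$ is of order $\sqrt{\log n}$ by \eqref{gauss}.

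iii) The restriction in part ii) is needed too, since the Bernoulli model of
Remark \ref{rem1} iv) has $\cK(A)\le n^{-1/2}$. Part i) holds without any restriction.
\end{remark}

\section{Proofs}

We write $\|f\|$ for the integral of a function $f\ge0$. The event $\{\eta_i(f)\le z\}$
says that $\Pi_i$ has no point in $\{(x,t):t<f(x)/z\}$, so it has probability
$e^{-\|f\|/z}$. Therefore, if $0<\|f\|<\infty$, then $\|f\|/\eta_i(f)$ is unit exponential
and
\begin{equation}\label{mean}
\E{\log\eta_i(f)}-\gamma=\log\|f\| .
\end{equation}
Directly from \eqref{eta}, for finitely many functions $f^j$ and constants $b_j\ge0$,
\begin{equation}\label{maxlin}
\max_j b_j\,\eta_i(f^j)=\eta_i\big(\max_j b_jf^j\big).
\end{equation}
Finally, \eqref{regret} shows that if $T=T_1\cup\dots\cup T_N$, then
\begin{equation}\label{union}
\cR(T)\le\log N+\max_{k\le N}\cR(T_k).
\end{equation}

\prooftheo{T1}
We may assume that $T$ is finite. We begin with \eqref{exp}. Set
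\[
Z_i(p):=\rho(p_i,q_i)\sqrt{\eta_i(p_i)/\eta_i(q_i)},
\]
where the affinity $\rho(p_i,q_i)$ is computed on $\cX_i$. Since
$\rho(p,q)=\prod_i\rho(p_i,q_i)$, the left side of \eqref{exp} equals $J_n$, where
\[
J_k:=\int\E{\max_{p\in T}\ \prod_{i\le k}Z_i(p)\prod_{i>k}p_i(x_i)}
\prod_{i>k}\mu_i(\mathrm{d}x_i),\qquad 0\le k\le n .
\]
Let $k\ge1$. Fix $\Pi_1,\dots,\Pi_{k-1}$ and $x_{k+1},\dots,x_n$, and apply Lemma \ref{L2}
on $\cX_k$ with the weights
\[
b_p=\prod_{i<k}Z_i(p)\prod_{i>k}p_i(x_i),\qquad p\in T .
\]
Integrating over the fixed variables gives $J_k\le J_{k-1}$. As $J_0=e^{\cR(T)}$, this
proves \eqref{exp}.

For the right inequality in \eqref{sandwich} we may assume that $s:=\max_{p\in T}D(p,q)$ is
finite. By \eqref{mean} we have $\E{G(q)}=0$. Jensen's inequality and \eqref{exp} then
yield $\frac12(\cW(T)-s)\le\cR(T)$.

For completeness we prove the left inequality as well. For $0\le k\le n$ let
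\[
V_k(x_1,\dots,x_k):=\E{\log\max_{p\in T}\ \prod_{i\le k}p_i(x_i)
\prod_{i>k}e^{-\gamma}\eta_i(p_i)}\in[-\infty,\infty).
\]
Then $V_0=\cW(T)$ and $e^{V_n(x)}=\max_{p\in T}p(x)$. It therefore suffices to show that
\begin{equation}\label{step}
\int e^{V_k(x_1,\dots,x_{k-1},y)}\,\mu_k(\mathrm{d}y)\le e^{V_{k-1}(x_1,\dots,x_{k-1})},
\qquad 1\le k\le n .
\end{equation}
Fix $x_1,\dots,x_{k-1}$ and put
\[
d_p:=\prod_{i<k}p_i(x_i)\prod_{i>k}e^{-\gamma}\eta_i(p_i),\qquad
F(y):=\max_{p\in T}d_p\,p_k(y).
\]
If $\prod_{i<k}p_i(x_i)=0$ for all $p\in T$, both sides of \eqref{step} vanish. Otherwise
$\log\|F\|$ is integrable, because $\max_pd_p\le\|F\|\le|T|\max_pd_p$. The function $F$ is
independent of $\Pi_k$, so \eqref{maxlin} and \eqref{mean} give
\[
V_{k-1}=\E{\log\eta_k(F)}-\gamma=\E{\log\|F\|}.
\]
Also $V_k(x_1,\dots,x_{k-1},y)=\E{\log F(y)}$. By Jensen's inequality
\[
e^{V_k(x_1,\dots,x_{k-1},y)-V_{k-1}}\le\E{F(y)/\|F\|},
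\]
and the right side integrates to $1$ in $y$. This proves \eqref{step}. \QED

\prooftheo{T2}
Cover $T$ by $N(T,s)$ sets $B(q,s)$. By \eqref{union} and the left inequality in
\eqref{sandwich},
\begin{equation}\label{up}
\cR(T)\le\log N(T,s)+\cW(T,s),\qquad s\ge0 .
\end{equation}
Next apply the right inequality in \eqref{sandwich} to the model $B(q,s)$ and its center
$q$. Since $\cR(B(q,s))\le\cR(T)$, we get
\begin{equation}\label{low}
\cW(T,s)\le2\cR(T)+s,\qquad s\ge0 .
\end{equation}

\underline{Ad ii)} Lemma \ref{L3} gives $\log N(T,8\cC)\le2\cC$. Taking $s=8\cC$ in
\eqref{up} and \eqref{low} we obtain \eqref{main2}. Moreover, as $\cC\le\cR(T)$,
\begin{equation}\label{twelve}
\log N(T,8\cC)+\cW(T,8\cC)\le2\cC+\cW(T,8\cC)\le2\cR(T)+10\cC\le12\cR(T).
\end{equation}

\underline{Ad i)} The left inequality in \eqref{main} is \eqref{up}. The right one is
trivial if $\cR(T)=\infty$. Otherwise $\cC<\infty$, and it follows from \eqref{twelve}.
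\QED

\prooftheo{T3}
\underline{Ad i)} Here $\cX_i=\{0,1\}$ with counting measure. Thus
\[
\eta_i(a_i)=\max\big(a_i/\cE_i,\,(1-a_i)/\cE_i'\big)
\]
with independent unit exponential variables $\cE_i,\cE_i'$. The variables
$U_i=\cE_i/(\cE_i+\cE_i')$ are independent and uniform, and
\[
\log\eta_i(a_i)-\gamma=\zeta(a_i,U_i)+\big(1-\gamma-\log(\cE_i+\cE_i')\big).
\]
The last bracket does not depend on $a$ and has mean zero. Hence $\E{\zeta(t,U_i)}=0$ for
all $t\in[0,1]$, and
\begin{equation}\label{WB}
\cW(S)=\E{\sup_{a\in S}\sum_{i=1}^n\zeta(a_i,U_i)},\qquad S\subset[0,1]^n .
\end{equation}
The claim now follows from Theorem \ref{T2}.

\underline{Ad ii)} We use the Bernoulli width $b$ and the facts {\bf F1}--{\bf F3} of
Section 5.

\emph{Upper bound.} For each $u$ the function $\zeta(\cdot,u)$ is $1/\delta$-Lipschitz on
$[\delta,1-\delta]$. By \eqref{sandwich}, \eqref{WB}, symmetrization and {\bf F2},
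\begin{equation}\label{Rb}
\cR(S)\le\cW(S)\le\frac2\delta\,b(S),\qquad S\subset[\delta,1-\delta]^n .
\end{equation}
Suppose that $A\subset S+\tau B_1^n$ and $R:=\cG(S)<\infty$. The Gaussian model with mean
set $S$ has redundancy at most $R$. By Lemma \ref{L3}, $S$ is a union of at most $e^{2R}$
sets $S_k$, each contained in a Euclidean ball of squared radius $32R$. Then \eqref{gauss}
gives $w(S_k)\le17R$.

Let $P$ be the coordinatewise projection of $\R^n$ onto $[\delta,1-\delta]^n$. By {\bf F2},
\[
b(PS_k)\le b(S_k)\le17\sqrt{\pi/2}\,R .
\]
Together with \eqref{union} and \eqref{Rb} this yields
\[
\cR(PS)\le2R+\frac{34\sqrt{\pi/2}}{\delta}\,R\le\frac{44}{\delta}\,R .
\]
Every $a\in A$ is within $\ell_1$-distance $\tau$ of a point of $PS$, because $Pa=a$ and
$P$ is a contraction in $\ell_1^n$. On $[\delta,1-\delta]^n$ the log-likelihood of each
outcome is $1/\delta$-Lipschitz in the $\ell_1$ norm. Therefore
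\[
\cR(A)\le\cR(PS)+\tau/\delta\le44(R+\tau)/\delta .
\]

\emph{Lower bound.} Put $R:=\cR(A)$, which is at most $n\log2$. By Lemma \ref{L3}, $A$ is
covered by at most $e^{2R}$ sets of the form $B=B(a',8R)$. Fix one of them and let
$a\in B$. Using $-\log\rho\ge1-\rho$ in each coordinate, we have
\[
8R\ge D(a,a')\ge\sum_{i=1}^n\Big[\big(\sqrt{a_i}-\sqrt{a_i'}\big)^2
+\big(\sqrt{1-a_i}-\sqrt{1-a_i'}\big)^2\Big]\ge|a-a'|^2 .
\]
Consequently,
\[
\KL(a'\,\|\,a)\le\sum_{i=1}^n\frac{(a_i-a_i')^2}{a_i(1-a_i)}\le\frac{16R}{\delta}.
\]
Let $X$ have the law $a'$ and write $\ell(t)=\log(t/(1-t))$. The log-likelihood ratio of
$a$ to $a'$ at $X$ is
\[
\sum_{i=1}^n\big(\ell(a_i)-\ell(a_i')\big)(X_i-a_i')-\KL(a'\,\|\,a).
\]
By \eqref{regret} and Jensen's inequality, its supremum over $a\in B$ has expectation at
most $R$. Hence
\begin{equation}\label{lin}
\E{\sup_{a\in B}\sum_{i=1}^n\ell(a_i)(X_i-a_i')}\le\frac{17R}{\delta}.
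\end{equation}
The centered variable $X_i-a_i'$ takes one value in $[-1,-\delta]$ and one in $[\delta,1]$.
It therefore dominates $\delta\epsilon_i$ in the convex order, where $\epsilon_i$ is a
symmetric sign. Since $\ell^{-1}$ is $1/4$-Lipschitz, {\bf F2} shows that the left side of
\eqref{lin} is at least $4\delta\,b(B)$. Thus $b(B)\le5R/\delta^2$.

Set $\tau:=5LR/\delta^2$ with $L$ from {\bf F3}. Then $B\subset S_B+\tau B_1^n$ for some
$S_B\subset\R^n$ with $w(S_B)\le\tau$. Let $S$ be the union of the sets $S_B$ over the
cover. We have $A\subset S+\tau B_1^n$, while \eqref{union} and \eqref{gauss} give
$\cG(S)\le2R+\tau$. It follows that
\[
\cK(A)\le2R+2\tau\le(10L+1)R/\delta^2 ,
\]
which is the lower bound in \eqref{Kfun}. \QED

\section{Appendix}

In the first two lemmas $(\cX,\mu)$ is a single $\sigma$-finite measure space and $\eta$ is
defined on it as in \eqref{eta}.

\begin{lem}\label{L1}
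For any probability densities $f,q$ on $\cX$
\[
\E{\sqrt{\eta(f)/\eta(q)}}\le2-\rho(f,q).
\]
\end{lem}

\prooflem{L1}
The variables $\cE_f=1/\eta(f)$ and $\cE_q=1/\eta(q)$ are unit exponential, and for
$u,v>0$
\[
\pk{\cE_f>u,\ \cE_q>v}=e^{-v\Lambda(u/v)},\qquad
\Lambda(z):=\int\max(zf,q)\td\mu .
\]
We have the identity
\[
\sqrt{\cE_q/\cE_f}=\frac14\int_0^\infty\!\!\int_0^\infty u^{-3/2}v^{-1/2}\,
\mathbb{I}(\cE_f\le u,\ \cE_q>v)\td u\td v .
\]
Take expectations, substitute $u=zv$ and use Frullani's integral to get
\[
\E{\sqrt{\cE_q/\cE_f}}
=\frac14\int_0^\infty z^{-3/2}\int_0^\infty\frac{e^{-v}-e^{-v\Lambda(z)}}{v}\td v\td z
=\frac14\int_0^\infty z^{-3/2}\log\Lambda(z)\td z .
\]
Since $\Lambda(z)\ge\max(z,1)\ge1$,
\[
\log\Lambda(z)\le\log\max(z,1)+\Lambda(z)-\max(z,1).
\]
The first term on the right contributes $\frac14\int_1^\infty z^{-3/2}\log z\td z=1$. The
difference $\Lambda(z)-\max(z,1)$ equals $\int(zf-q)_+\td\mu$ for $z\le1$ and
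$\int(q-zf)_+\td\mu$ for $z>1$. For all numbers $\alpha,\beta\ge0$, direct integration
gives
\[
\int_0^1z^{-3/2}(z\alpha-\beta)_+\td z+\int_1^\infty z^{-3/2}(\beta-z\alpha)_+\td z
=2\big(\sqrt\alpha-\sqrt\beta\big)^2 .
\]
By Tonelli's theorem the expectation is thus at most
\[
1+\frac12\int(\sqrt f-\sqrt q)^2\td\mu=2-\rho(f,q).
\]
\QED

\begin{lem}\label{L2}
For any probability densities $q,p^1,\dots,p^M$ on $\cX$ and any $b_1,\dots,b_M\ge0$
\begin{equation}\label{one}
\E{\max_{j\le M}\ b_j\,\rho(p^j,q)\sqrt{\eta(p^j)/\eta(q)}}
\le\int\max_{j\le M}b_j\,p^j\td\mu .
\end{equation}
\end{lem}

\prooflem{L2}
Write $\rho_j=\rho(p^j,q)$. We may assume that $b_j\rho_j>0$ for some $j$. Define
\[
m:=\Big(\int\max_j\,(b_j\rho_j)^2p^j\td\mu\Big)^{1/2},\qquad
c_j:=\frac{b_j\rho_j}{m},\qquad f:=\max_j c_j^2\,p^j .
\]
Then $f$ is a probability density. Put $\kappa:=\rho(f,q)$. By \eqref{maxlin} and
Lemma \ref{L1}, the left side of \eqref{one} equals
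\[
m\,\E{\sqrt{\eta(f)/\eta(q)}}\le m(2-\kappa).
\]
From $f\ge c_j^2p^j$ we get $\kappa\ge c_j\rho_j$ for every $j$. In particular $\kappa>0$.

Now let $x$ satisfy $f(x)>0$ and choose $j$ with $f(x)=c_j^2p^j(x)$. Then $c_j\rho_j>0$ and
\[
b_jp^j(x)=\frac{m\,c_j\,p^j(x)}{\rho_j}=\frac{m f(x)}{c_j\rho_j}\ge\frac{m f(x)}{\kappa}.
\]
Hence the right side of \eqref{one} is at least $m/\kappa$. The claim follows because
$2-\kappa\le1/\kappa$. \QED

The next lemma is a consequence of the lower bound on mutual information due to Haussler
and Opper \cite{HO}, whose short proof we include.

\begin{lem}\label{L3}
If $\cC=\cC(T)<\infty$, then $N(T,8\cC)\le e^{2\cC}$.
\end{lem}

\prooflem{L3}
Let $M\ge2$ and suppose that $p^1,\dots,p^M\in T$ satisfy $D(p^j,p^k)>8\cC$ for $j\ne k$.
Put
\[
\bar p:=\frac1M\sum_jp^j,\qquad \omega_j:=\frac{p^j}{M\bar p},\qquad
I:=\frac1M\sum_j\KL(p^j\,\|\,\bar p).
\]
For any density $Q$ we have $M^{-1}\sum_j\KL(p^j\|Q)=I+\KL(\bar p\|Q)\ge I$, so $I\le\cC$.
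Two applications of Jensen's inequality give
\begin{align*}
\log M-I=\int\bar p\sum_j\omega_j\log\frac1{\omega_j}\td\mu
&\le\int\bar p\,\log\Big(\sum_j\sqrt{\omega_j}\Big)^2\td\mu\\
&\le\log\Big(\frac1M\sum_{j,k}\rho(p^j,p^k)\Big).
\end{align*}
Since $\rho(p^j,p^k)<e^{-4\cC}$ for $j\ne k$, we obtain
\[
e^{-\cC}<\frac1M+\Big(1-\frac1M\Big)e^{-4\cC}.
\]
This is impossible if $\cC=0$. If $\cC>0$, it means that
\[
M<e^{\cC}\,\frac{1-e^{-4\cC}}{1-e^{-3\cC}}\le\frac43\,e^{\cC},
\]
where the last step uses the concavity of $1-e^{-x}$. As $M\ge2$, this forces
$e^{\cC}>3/2$, and hence $M<e^{2\cC}$.

Thus every family in $T$ with mutual distances greater than $8\cC$ has at most $e^{2\cC}$
elements. For a maximal such family the sets $B(p^j,8\cC)$ cover $T$. \QED

We close with the known results used in Remark \ref{rem1} and in the proof of
Theorem \ref{T3}. For non-empty $S\subset\R^n$ let
$b(S):=\E{\sup_{t\in S}\sum_{i=1}^n\epsilon_it_i}$, where the $\epsilon_i$ are independent
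symmetric signs.

\begin{itemize}
\item[{\bf F1}:] We have $\cG(S)\le w(S)$. This is McMullen's inequality \cite{McM}, in
the form given by Vitale \cite{Vit}. Combined with the translation invariance of $\cG$ and
Jensen's inequality, it gives
\begin{equation}\label{gauss}
w(S)-r^2/2\le\cG(S)\le w(S)\qquad\text{whenever } S\subset B_2(a,r).
\end{equation}

\item[{\bf F2}:] If $\phi_1,\dots,\phi_n$ are $K$-Lipschitz real functions, then
\[
b\big(\{(\phi_1(t_1),\dots,\phi_n(t_n)):t\in S\}\big)\le K\,b(S).
\]
Moreover, $b(S)\le\sqrt{\pi/2}\,w(S)$. See \cite[Chapter 4]{LT}.

\item[{\bf F3}:] There is a universal constant $L$ such that for every bounded $S$ one can
find $S'\subset\R^n$ with
\[
S\subset S'+L\,b(S)B_1^n\qquad\text{and}\qquad w(S')\le L\,b(S).
\]
This is the theorem of Bednorz and Lata\l a \cite{BL}.
\end{itemize}

\end{document}
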